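\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\begin{document}

\title[Projections to planes along convex curves]{Sharp bounds for projections to planes in $\R^{3}$ \\ along convex curves of directions}
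\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $\Gamma \subset S^{2}$ be a convex curve, with no assumptions on smoothness or curvature, and let $q(e)$ be its order of contact with great circles at $e \in \Gamma$. Let $\pi_{e}$ be the orthogonal projection to $e^{\perp}$. We show that every Borel set $K \subset \R^{3}$ satisfies
\[ \Hd \pi_{e}(K) \geq \min\left\{\Hd K,\ 1 + \tfrac{\Hd K}{3} + \tfrac{1}{q(e)},\ 2\right\} \]
for $\calH^{1}$ almost every $e \in \Gamma$ with $q(e) < \infty$, and that this is sharp. In particular, the Marstrand--Mattila theorem holds along $\Gamma$ if $q \leq 3$, and $3$ is the optimal threshold. The case of $C^{2}$ curves with non-vanishing geodesic curvature, where $q = 2$, is due to Gan, Guo, Guth, Harris, Maldague and Wang. An earlier bound of Orponen and Venieri for circles appears as the limit $q \to \infty$. The proof does not use decoupling. \end{abstract}

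\maketitle

\section{Introduction}

How much must a curve of directions bend for the projections along it to preserve Hausdorff dimension? For $e \in S^{2}$, let $\pi_{e} \colon \R^{3} \to e^{\perp}$ be the orthogonal projection. By the theorem of Marstrand \cite{Mar} and Mattila \cite{Ma}, every Borel set $K \subset \R^{3}$ satisfies
\begin{equation}\label{MM} \Hd \pi_{e}(K) = \min\{\Hd K,2\} \end{equation}
for $\calH^{2}$ almost every $e \in S^{2}$. Orponen and Venieri \cite{OV} proved that if $\Gamma \subset S^{2}$ is a circle other than a great circle, then
\begin{equation}\label{OVbound} \Hd \pi_{e}(K) \geq \min\left\{\Hd K, 1 + \tfrac{\Hd K}{3}\right\} \end{equation}
for $\calH^{1}$ almost every $e \in \Gamma$. Gan, Guo, Guth, Harris, Maldague and Wang \cite{G6} later obtained \eqref{MM} almost everywhere on every $C^{2}$ curve with non-vanishing geodesic curvature. In this paper we drop both the smoothness and the curvature, and find the optimal bound for convex curves.

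We call $\Gamma \subset S^{2}$ a \emph{curve} if each of its points has a neighbourhood in $\Gamma$ of the form
\begin{equation}\label{graph} \left\{\frac{\Lambda\gamma(\theta)}{|\Lambda\gamma(\theta)|} : \theta \in [0,1]\right\}, \qquad \gamma(\theta) = (\varphi(\theta),\theta,1), \end{equation}
where $\Lambda$ is an invertible linear map and $\varphi$ is Lipschitz. The curve is \emph{convex} if $\varphi$ can always be taken convex. Let $w(e,r)$ be the infimum of those $w > 0$ for which $\Gamma \cap B(e,r)$ lies in the $w$-neighbourhood of a $2$-dimensional subspace. The \emph{order of contact} at $e \in \Gamma$ is
\[ q(e) := \limsup_{r \to 0} \frac{\log w(e,r)}{\log r}, \]
with $q(e) = \infty$ if $w(e,r) = 0$ for some $r > 0$. The curves in \cite{OV,G6} are convex and have $q \equiv 2$.

\begin{thm}\label{main} Let $\Gamma \subset S^{2}$ be a convex curve, and let $K \subset \R^{3}$ be a Borel set. Then
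\[ \Hd \pi_{e}(K) \geq \min\left\{\Hd K,\ 1 + \frac{\Hd K}{3} + \frac{1}{q(e)},\ 2\right\} \]
for $\calH^{1}$ almost every $e \in \Gamma$ with $q(e) < \infty$. In particular, \eqref{MM} holds for $\calH^{1}$ almost every $e \in \Gamma$ with $q(e) \leq 3$. \end{thm}

The bound cannot be improved, and convexity cannot be omitted:

\begin{thm}\label{sharp} \textup{(a)} For every $q \in (2,\infty)$ there is a convex curve $\Gamma_{q}$, with $q(e) \leq q$ and zero curvature at almost every point, which has the following property. For every $a \in [0,3]$ there is a compact set $K \subset \R^{3}$ with $\Hd K = a$ and
\[ \Hd \pi_{e}(K) \leq \min\left\{a,\ 1 + \tfrac{a}{3} + \tfrac{1}{q},\ 2\right\}, \qquad e \in \Gamma_{q}. \]

\textup{(b)} There are a non-convex curve $\Gamma$ with $q(e) \leq 3$ almost everywhere, and a compact set $K$ with $\Hd K = 2$, such that $\Hd \pi_{e}(K) \leq \tfrac{11}{6}$ for all $e \in \Gamma$. \end{thm}

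Thus \eqref{MM} holds almost everywhere on $\Gamma_{q}$ for $2 < q \leq 3$, although the curvature vanishes almost everywhere, and it fails for $q > 3$. Letting $q \to \infty$ shows that \eqref{OVbound} is exactly the best bound valid for all convex curves with finite order of contact. The condition $q(e) < \infty$ is needed: if $\Gamma$ is a great circle and $K$ is its plane, then every $\pi_{e}(K)$ is a line.

\subsection{Earlier results} The case $\Hd K \leq 1$ needs no curvature, see J\"arvenp\"a\"a, J\"arvenp\"a\"a, Ledrappier and Leikas \cite{JJLL}. F\"assler and Orponen \cite{FO} conjectured \eqref{MM} for curves with non-vanishing geodesic curvature. Partial results were obtained in \cite{FO,O,OO,OV} and by Harris \cite{Ha}, before the conjecture was settled in \cite{G6} with the help of decoupling for the cone. Higher-dimensional versions for smooth non-degenerate curves are due to Gan, Guo and Wang \cite{GGW} and to Jeon and Oh \cite{JO}.

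Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} recently proved \eqref{MM} for measures on $S^{2}$ which are quantitatively far from great circles at most locations and scales. Length measure on a curve is not of this kind, since a curve has tangents almost everywhere. We know of no earlier proof of \eqref{MM}, or even of \eqref{OVbound}, for a curve whose curvature vanishes almost everywhere.

For the curves considered in \cite{G6}, that paper also bounds the dimension of the exceptional set, and shows that the projections have positive area when $\Hd K > 2$. We do not extend those two statements here.

\subsection{An outline of the proof} Let $\mu$ be a Frostman measure on $K$. We record the $\mu$ measures of all $\delta^{u_{0}} \times \delta^{u_{1}} \times \delta^{u_{2}}$ boxes around a point, with axes along the normal of $\Gamma$ at $e$, the tangent, and $e$ itself. For a typical point and a typical $e$, these measures are $\delta^{h(u) + o(1)}$ along a sequence of scales, where $h$ is Lipschitz and submodular. The task is to bound $h(1,1,0)$ from below.

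When $e$ moves along a short arc, a box of suitable shape is sheared in one coordinate plane only. Classical planar projection estimates then give inequalities between the partial derivatives of $h$. There are two such regimes, and submodularity allows both inequalities to be used on the surface where they meet. From this we obtain three sets of scales, such that the sum of two of them avoids the third. The continuous form of Mann's $\alpha + \beta$ theorem finishes the proof.

Several ingredients are borrowed. Encoding measures by Lipschitz functions of the scale goes back to Keleti and Shmerkin \cite{KS}, and applying projection theorems on short ranges of scales to Hochman and Shmerkin \cite{HS}. Working at one typical point is in the spirit of Lutz and Stull \cite{LS}. Submodularity for non-isotropic boxes is central in the multislicing method of B\'enard and He \cite{BH}. The examples are variants of the lattice construction of Kaufman and Mattila \cite{KM}.

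\subsection{Why $3$?} Order of contact $q$ allows $\Gamma$ to be $\delta$-close to a polygon with $M = \delta^{-1/q}$ sides. Suppose that the sides lie on rational planes, and that $K$ resembles a suitable lattice with $\delta^{-a}$ points. Then, for each side, $K$ is covered by about $M\delta^{-a/3}$ translates of the corresponding plane. If $e$ lies on that side, each translate projects to a line, so about $\delta^{-1 - a/3 - 1/q}$ discs of radius $\delta$ cover $\pi_{e}(K)$. For $a = 2$ this is a loss precisely when $q > 3$. Section \ref{sharpSection} makes this rigorous.

\begin{notation} Logarithms have base $2$, and $0 \in \N$. The Lebesgue measure of $A \subset \R$ is $|A|$. Coordinates in $\R^{3}$ are indexed by $0,1,2$, and $\be_{0},\be_{1},\be_{2}$ is the standard basis. We write $u \vee u'$ and $u \wedge u'$ for the coordinatewise maximum and minimum. If $\calP$ is a partition, $\calP(z)$ is the cell containing $z$. The notation $A \lesssim B$ means $A \leq CB$, where $C$ may depend on the fixed curve and measure. \end{notation}

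\section{Proof of the main theorem}

\subsection{Reductions, coordinates, and partitions} The dimension of a linear image of $K$ depends only on the kernel of the map. Also, $e \mapsto \Lambda e/|\Lambda e|$ is bi-Lipschitz and preserves great circles, hence preserves $q(e)$. So we may assume that $\Gamma$ is given by \eqref{graph}, with $\Lambda$ the identity and $\varphi$ convex. We write $q(\theta)$ for the order of contact at $\gamma(\theta)/|\gamma(\theta)|$, and $\varphi'$ for the right derivative on $[0,1)$.

We may also assume that $K \subset [0,1)^{3}$ and $\Hd K > 0$. Fix $0 < a < \Hd K$ and a probability measure $\mu$, compactly supported in $K$, with $\mu(B(z,r)) \lesssim r^{a}$ for all balls.

For $\theta \in [0,1)$, define linear coordinates on $\R^{3}$ by
\[ X_{2}^{\theta}(z) := z_{2}, \quad X_{1}^{\theta}(z) := z_{1} - \theta z_{2}, \quad X_{0}^{\theta}(z) := z_{0} - \varphi(\theta)z_{2} - \varphi'(\theta)X_{1}^{\theta}(z). \]
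The kernel of $(X_{0}^{\theta},X_{1}^{\theta})$ is spanned by $\gamma(\theta)$. For two parameters $\theta,\theta_{0}$,
\begin{equation}\label{shear} X_{1}^{\theta} = X_{1}^{\theta_{0}} - (\theta - \theta_{0})X_{2}^{\theta_{0}}, \qquad X_{0}^{\theta} = X_{0}^{\theta_{0}} - \xi X_{1}^{\theta_{0}} + \zeta X_{2}^{\theta_{0}}, \end{equation}
where $\xi = \varphi'(\theta) - \varphi'(\theta_{0})$ and $\zeta = (\theta - \theta_{0})\varphi'(\theta) - \varphi(\theta) + \varphi(\theta_{0})$. Convexity gives $|\zeta| \leq |\xi||\theta - \theta_{0}|$.

For $k \in \N^{3}$, let $\calP_{\theta}^{k}$ be the partition of $\R^{3}$ according to the three integers $\lfloor 2^{k_{i}}X_{i}^{\theta} \rfloor$. For $j \in \N$, let $\calJ_{j}$ be the partition of $[0,1)$ according to $\lfloor 2^{j}\varphi' \rfloor$. By convexity, its cells are intervals. The \emph{information functions} of a pair $(z,\theta)$ are
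\[ I(k) = I_{z,\theta}(k) := -\log \mu(\calP_{\theta}^{k}(z)), \qquad t(j) := -\log |\calJ_{j}(\theta)|. \]
They are non-decreasing, and finite for almost every pair. We will compare them using the following standard fact.

\begin{lemma}\label{info} Let $\nu$ be a probability measure, let $\calP,\calQ,\calR$ be countable measurable partitions, and write $H_{\calP}(z) := -\log \nu(\calP(z))$. Each of the following holds outside a set of measure at most $2^{-b}$.
\begin{itemize}
\item[(a)] $H_{\calQ} \leq H_{\calP} + \log N + b$, if every cell of $\calP$ meets at most $N$ cells of $\calQ$.
\item[(b)] $H_{\calP \vee \calQ} + H_{\calR} \leq H_{\calP} + H_{\calQ} + b$, if $\calP$ and $\calQ$ refine $\calR$. Here $\calP \vee \calQ$ is the common refinement.
\end{itemize} \end{lemma}

\begin{proof} In (a), the integral of $2^{H_{\calQ} - H_{\calP}}$ is at most $\sum_{P \cap Q \neq \emptyset} \nu(P) \leq N$. In (b), the integral of $2^{H_{\calP \vee \calQ} + H_{\calR} - H_{\calP} - H_{\calQ}}$ is at most $\sum_{R}\sum_{P,Q \subset R} \nu(P)\nu(Q)/\nu(R) = 1$. Apply Chebyshev's inequality. \end{proof}

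\subsection{Estimating the information function} For $\alpha \in [0,2]$ and $\tau \in (0,1]$, write
\[ \psi(\alpha,\tau) := \max\left\{\tfrac{\alpha}{2},\ \min\{1,\alpha + \tau - 1\}\right\}. \]
The next lemma discretises two known planar bounds. The exponent $\alpha + \tau - 1$ comes from Falconer \cite{Fa1} and Peres and Schlag \cite{PS}, and $\alpha/2$ appears in Oberlin \cite{Ob}. A proof is given in Appendix \ref{appendixA}.

\begin{lemma}\label{planar} Let $m \in \N$, $\delta = 2^{-m}$ and $L,M \geq 1$. Let $\mu_{0}$ be a probability measure on $[0,1]^{2}$, let $S$ be a Borel set, and let $\nu_{0}$ be a measure on $[-1,1]$ of mass at most $1$. Assume that
\[ \mu_{0}(S \cap B(x,r)) \leq Lr^{\alpha} \quad \text{and} \quad \nu_{0}(B(\lambda,r)) \leq Lr^{\tau} \]
for all balls of radius $r \geq \delta$. Let $\calT_{\lambda}$ be the partition of $\R^{2}$ into strips according to $\lfloor (x_{1} - \lambda x_{2})/\delta \rfloor$. Then
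\[ (\mu_{0} \times \nu_{0})\left\{(x,\lambda) : x \in S,\ \mu_{0}(\calT_{\lambda}(x)) \geq (LM)^{4/\tau}\delta^{\psi(\alpha,\tau)}\right\} \lesssim \frac{m + 1}{M}. \] \end{lemma}

\begin{lemma}\label{typical} For almost every pair $(z,\theta)$, with respect to the product of $\mu$ and Lebesgue measure, the following statements hold for all rational $\alpha \in [0,2]$ and $\tau \in (0,1]$. The errors $o(n)$ are uniform over $k,k' \in \{0,\ldots,n\}^{3}$ and $j,m,\ell \in \{0,\ldots,n\}$.
\begin{itemize}
\item[(i)] We have $I(k + m\be_{i}) \leq I(k) + m + o(n)$, $t(j + m) \leq t(j) + m + o(n)$, and $I(k \vee k') + I(k \wedge k') \leq I(k) + I(k') + o(n)$.
\item[(ii)] Suppose that $k_{0} - k_{1} = j$, $k_{1} + m - k_{2} \leq t(j)$, and for $r = 0,\ldots,m$,
\[ I(k + r\be_{0} + r\be_{1}) - I(k) \geq \alpha r - \ell, \qquad t(j + r) - t(j) \geq \tau r - \ell. \]
Then $I(k + m\be_{0}) - I(k) \geq \psi(\alpha,\tau)m - 4\ell/\tau - o(n)$.
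\item[(iii)] Suppose that $k_{0} - k_{1} \leq j$, $k_{1} - k_{2} = \lfloor t(j) \rfloor$, and for $r = 0,\ldots,m$,
\[ I(k + r\be_{1} + r\be_{2}) - I(k) \geq \alpha r - \ell. \]
Then $I(k + m\be_{1}) - I(k) \geq \min\{1,\alpha\}m - 4\ell - o(n)$.
\end{itemize} \end{lemma}

\begin{proof} Fix $\alpha$ and $\tau$. Call a set of pairs \emph{negligible} if its measure is at most $n^{O(1)}2^{-\sqrt{n}}$. There are $n^{O(1)}$ choices of the integer parameters. By the Borel--Cantelli lemma, it suffices to prove each statement for fixed parameters, with error $O_{\tau}(\sqrt{n})$, outside a negligible set. Then (i) follows directly from Lemma \ref{info}.

For (ii) and (iii), fix an interval $J \in \calJ_{j}$ of positive length, and a point $\theta_{J} \in J$. Note that $t(j) = -\log |J|$ is constant on $J$. For $\theta \in J$ and $\theta_{0} = \theta_{J}$, the coefficients in \eqref{shear} satisfy
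\[ |\theta - \theta_{J}| \leq 2^{-t(j)}, \qquad |\xi| \leq 2^{-j}, \qquad |\zeta| \leq 2^{-j - t(j)}. \]
Hence, if $k_{0}' - k_{1}' \leq j$ and $k_{1}' - k_{2}' \leq t(j)$, every cell of $\calP_{\theta}^{k'}$ meets $O(1)$ cells of $\calP_{\theta_{J}}^{k'}$, and conversely. By Lemma \ref{info}(a), outside a negligible set,
\begin{equation}\label{frozen} I_{z,\theta}(k') = I_{z,\theta_{J}}(k') + O(\sqrt{n}). \end{equation}
This applies to all the vectors $k + r\be_{0} + r\be_{1}$ in (ii), and $k + r\be_{1} + r\be_{2}$ in (iii).

We prove (ii). Fix $P \in \calP_{\theta_{J}}^{k}$ with $\mu(P) > 0$. Let $\mu_{0}$ be the image of $\mu|_{P}/\mu(P)$ under $(2^{k_{0}}X_{0}^{\theta_{J}},2^{k_{1}}X_{1}^{\theta_{J}})$, translated to $[0,1)^{2}$. Let $S$ be the set of points whose dyadic squares of side $2^{-r}$ have $\mu_{0}$ measure at most $2^{-\alpha r + \ell + C\sqrt{n}}$ for $r = 0,\ldots,m$. If $C$ is large, then \eqref{frozen} and the hypothesis on $I$ place the image of $z$ in $S$.

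Put $\lambda(\theta) := 2^{j}\xi \in [-1,1]$. Restrict normalised Lebesgue measure on $J$ to those $\theta$ which satisfy the hypothesis on $t$, and let $\nu_{0}$ be its image under $\lambda$. The preimage under $\lambda$ of a ball of radius $2^{-r}$ meets $O(1)$ cells of $\calJ_{j + r}$. So Lemma \ref{planar} applies with $L = 2^{\ell + O(\sqrt{n})}$ and $M = 2^{\sqrt{n}}$.

Let $\calQ_{\theta}$ be the partition of $\R^{3}$ obtained by pulling the strips $\calT_{\lambda(\theta)}$ back to each cell $P$. Summing over $P$ and $J$, we find that outside a negligible set the hypotheses of (ii) imply
\[ -\log \mu(\calQ_{\theta}(z)) - I(k) \geq \psi(\alpha,\tau)m - 4\ell/\tau - O_{\tau}(\sqrt{n}). \]
Inside $P$, the cells of $\calQ_{\theta}$ are the preimages of consecutive intervals of length $2^{-k_{0} - m}$ under
\[ X_{0}^{\theta_{J}} - \xi X_{1}^{\theta_{J}} = X_{0}^{\theta} - \zeta X_{2}^{\theta}. \]
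On a cell of $\calP_{\theta}^{k + m\be_{0}}$, the term $\zeta X_{2}^{\theta}$ varies by at most $2^{-j - t(j) - k_{2}} \leq 2^{-k_{0} - m}$. Such a cell therefore meets $O(1)$ cells of $\calQ_{\theta}$, and Lemma \ref{info}(a) completes the proof of (ii).

The proof of (iii) is the same, with the map $(2^{k_{1}}X_{1}^{\theta_{J}},2^{k_{2}}X_{2}^{\theta_{J}})$ and with $\lambda(\theta) := 2^{k_{1} - k_{2}}(\theta - \theta_{J}) \in [-1,1]$. The image of normalised Lebesgue measure on $J$ now has density at most $2$, so we may take $\tau = 1$, and $\psi(\alpha,1) = \min\{1,\alpha\}$. By \eqref{shear}, the strips pull back to preimages of intervals of length $2^{-k_{1} - m}$ under $X_{1}^{\theta}$. Hence every cell of $\calP_{\theta}^{k + m\be_{1}}$ meets $O(1)$ cells of $\calQ_{\theta}$, as required. \end{proof}

\subsection{Passing to the limit}

\begin{definition} A \emph{profile of order $q < \infty$} is a pair of functions $h \colon [0,\infty)^{3} \to \R$ and $T \colon [0,\infty) \to \R$ with the following properties.
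\begin{itemize}
\item[(P1)] $h$ is non-decreasing and $1$-Lipschitz in each variable, and \emph{submodular}: $h(u \vee u') + h(u \wedge u') \leq h(u) + h(u')$.
\item[(P2)] $T$ is non-decreasing and $1$-Lipschitz, $T(0) = 0$, and $qT(v) \geq v + T(v)$.
\item[(P3)] If $h$ is differentiable at $u \in (0,\infty)^{3}$, $v := u_{0} - u_{1} > 0$, $u_{1} - u_{2} = T(v)$, and $T'(v)$ exists and is positive, then $\partial_{0}h \geq \psi(\partial_{0}h + \partial_{1}h,T'(v))$ at $u$.
\item[(P4)] If $h$ is differentiable at $u \in (0,\infty)^{3}$ and $u_{1} - u_{2} \geq T((u_{0} - u_{1})_{+})$, then $\partial_{1}h \geq \min\{1,\partial_{1}h + \partial_{2}h\}$ at $u$.
\end{itemize} \end{definition}

Submodularity implies that the increments of $h$ in one variable are non-increasing functions of the other two variables.

\begin{lemma}\label{limit} For almost every pair $(z,\theta)$ with $q(\theta) < \infty$, the following holds. If $s := \liminf_{n \to \infty} I(n,n,0)/n$, then there is a profile $(h,T)$ of order $q(\theta)$ with
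\begin{equation}\label{boundary} h(1,1,1) \geq a, \qquad h(1,1,0) = s, \qquad h(y,y,0) \geq sy \quad \text{for } y \in [0,1]. \end{equation} \end{lemma}

\begin{proof} Take a pair as in Lemma \ref{typical}, and let $n \to \infty$ along a sequence which realises $s$. By part (i) of that lemma and the Arzel\`a--Ascoli argument, we may pass to a subsequence along which
\[ I(\lfloor nu \rfloor)/n \to h(u) \quad \text{and} \quad t(\lfloor nv \rfloor)/n \to T(v) \]
locally uniformly. The limits satisfy (P1) and the first three conditions of (P2). The cells of $\calP_{\theta}^{(n,n,n)}$ have diameter $\lesssim 2^{-n}$, so $h(1,1,1) \geq a$. The rest of \eqref{boundary} follows from the definition of $s$.

By the Borel--Cantelli lemma, we may assume that $[\theta - r,\theta + r] \subset \calJ_{j}(\theta)$ for all large $j$, where $r := 2^{-t(j)}/j^{2}$. On this interval $\varphi'$ varies by at most $2^{-j}$, so $\gamma$ stays within $2^{-j}r$ of its tangent plane at $\theta$. For every $q' > q(\theta)$ and large $j$, this forces $r^{q'} \lesssim 2^{-j}r$, that is,
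\[ (q' - 1)(t(j) + 2\log j) \geq j - O(1). \]
In the limit, $(q(\theta) - 1)T(v) \geq v$. This completes the proof of (P2).

Let $u$ be as in (P3). Fix rationals $0 \leq \alpha \leq \partial_{0}h(u) + \partial_{1}h(u)$ and $0 < \tau \leq T'(v)$, and let $\eta > 0$. Put $u' := u + 2\epsilon\be_{2}$. If $\epsilon > 0$ is small, differentiability gives
\[ h(u' + r\be_{0} + r\be_{1}) - h(u') \geq \alpha r - \eta\epsilon, \qquad T(v + r) - T(v) \geq \tau r - \eta\epsilon \]
for $r \in [0,\epsilon]$. Apply Lemma \ref{typical}(ii) with $k = \lfloor nu' \rfloor$, $j = k_{0} - k_{1}$, $m = \lfloor \epsilon n \rfloor$ and $\ell = \lceil 2\eta\epsilon n \rceil$. This is allowed for large $n$, because $(k_{1} + m - k_{2})/n \to T(v) - \epsilon$ and $t(j)/n \to T(v)$. We obtain
\[ h(u' + \epsilon\be_{0}) - h(u') \geq (\psi(\alpha,\tau) - 8\eta/\tau)\epsilon. \]
Letting $\epsilon \to 0$ and then $\eta \to 0$ gives $\partial_{0}h(u) \geq \psi(\alpha,\tau)$. Since $\psi$ is continuous, (P3) follows.

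Let $u$ be as in (P4). Since $T$ is continuous and unbounded, there is $v \geq (u_{0} - u_{1})_{+}$ with $T(v) = u_{1} - u_{2}$. Put $j = \lceil nv \rceil + 1$, $k_{0} = \lfloor nu_{0} \rfloor$, $k_{1} = \lfloor nu_{1} \rfloor$ and $k_{2} = k_{1} - \lfloor t(j) \rfloor$. Then $k_{0} - k_{1} \leq j$ and $k/n \to u$. The preceding argument, with $u' = u$ and Lemma \ref{typical}(iii), gives (P4). \end{proof}

\subsection{A lower bound for profiles} The following lemma is the core of the proof.

\begin{lemma}\label{mainLemma} If a profile of order $q$ satisfies \eqref{boundary}, then
\[ s \geq \min\left\{a,\ 1 + \tfrac{a}{3} + \tfrac{1}{q},\ 2\right\}. \] \end{lemma}

We first set up notation and collect three tools. The \emph{deficiency}
\[ D(u) := u_{0} + u_{1} + u_{2} - h(u) \]
is non-decreasing and $1$-Lipschitz in each variable. Its increments in one variable are non-decreasing in the other two, a property we call \emph{supermodularity}. Write $d_{i} := \partial_{i}D = 1 - \partial_{i}h$.

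Let $\sigma \mapsto v(\sigma)$ be the inverse of the bi-Lipschitz map $v \mapsto v + T(v)$. The surface appearing in (P3) is parametrised by
\[ u(c,\sigma) := (c,\ c - v(\sigma),\ c - \sigma), \qquad 0 < \sigma < c. \]
Let $V$ be the set of $\sigma > 0$ for which $T'(v(\sigma))$ exists and is positive. Suppose that $\sigma \in V$, that $h$ is differentiable at $u(c,\sigma)$, and that $d_{0} > 0$ there. The two terms of $\psi$ in (P3) give $d_{1} \geq d_{0}$ and $d_{1} \geq T'(v(\sigma))$. In particular $\partial_{1}h < 1$, so (P4) gives $\partial_{2}h = 0$. In summary, at such points,
\begin{equation}\label{chain} d_{0} > 0 \quad \Longrightarrow \quad d_{1} \geq \max\{d_{0},T'(v(\sigma))\} \ \text{ and } \ d_{2} = 1. \end{equation}
The surface has zero volume, so Rademacher's theorem does not provide any points at which to use \eqref{chain}. Submodularity does.

\begin{lemma}\label{wall} For almost every $(c,\sigma)$ with $\sigma \in V$ and $\sigma < c$, the function $h$ is differentiable at $u(c,\sigma)$. \end{lemma}

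\begin{proof} Call $u$ \emph{$i$-regular} if $\partial_{i}h(u)$ exists and
\[ h(u' + \epsilon\be_{i}) - h(u') = \epsilon\,\partial_{i}h(u) + o(|u' - u| + |\epsilon|) \]
as $u' \to u$ and $\epsilon \to 0$. For almost every $c$, the derivative $\partial_{0}h(c,r)$ exists for all rational $r \in (0,\infty)^{2}$, and it is non-increasing in $r$. Fix such a $c$. For $x \in (0,\infty)^{2}$, put
\[ m^{-}(x) := \sup_{r > x} \partial_{0}h(c,r) \leq \inf_{r < x} \partial_{0}h(c,r) =: m^{+}(x), \]
where $r$ is rational and the inequalities are strict in both coordinates. For rational $r < x < r'$, the increments of $h$ in the direction $\be_{0}$ near $(c,x)$ lie between the corresponding increments of $h(\cdot,r')$ and $h(\cdot,r)$. Hence $(c,x)$ is $0$-regular whenever $m^{-}(x) = m^{+}(x)$.

If $x < x'$, then $m^{+}(x') \leq m^{-}(x)$. The points $(c - v(\sigma),c - \sigma)$ decrease strictly in both coordinates as $\sigma$ grows, so their intervals $(m^{-},m^{+})$ are disjoint. Thus $u(c,\sigma)$ is $0$-regular for all but countably many $\sigma$.

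Next fix the last coordinate $y = c - \sigma$. The other two coordinates are $y + \sigma$ and $y + T(v(\sigma))$, and both are strictly increasing functions of $\sigma \in V$. The same argument shows that, for almost every $y$, the point $u(y + \sigma,\sigma)$ is $2$-regular for all but countably many $\sigma \in V$.

Finally, for fixed $\sigma$, the Lipschitz function $c \mapsto h(u(c,\sigma))$ is differentiable almost everywhere. By Fubini's theorem, for almost every $(c,\sigma)$ with $\sigma \in V$, the point $u(c,\sigma)$ is $0$-regular and $2$-regular, and $h$ has a derivative there in the direction $(1,1,1)$. Since $(1,1,1),\be_{0},\be_{2}$ form a basis, this implies differentiability. \end{proof}

The second tool is the continuous analogue of Mann's theorem \cite{Mann}. It is due to Macbeath \cite{Mac}; see Nathanson \cite{Na} for a more general form. We only need it for open sets.

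\begin{thm}\label{mann} Let $A_{1},A_{2} \subset (0,\rho)$ be open, and let $\alpha_{1},\alpha_{2} > 0$. If $|A_{i} \cap [0,x]| \geq \alpha_{i}x$ for all $x \in [0,\rho]$ and $i \in \{1,2\}$, then
\[ |(A_{1} + A_{2}) \cap [0,\rho]| \geq \min\{1,\alpha_{1} + \alpha_{2}\}\rho. \] \end{thm}

The third tool is a version of Riesz's rising sun lemma.

\begin{lemma}\label{sun} Let $f \colon [0,\rho] \to \{0\} \cup (1,2]$ be measurable, with $\int_{0}^{x} f \geq \alpha x$ for all $x \in [0,\rho]$. Then
\[ A(f) := \Big\{x \in (0,\rho) : \int_{x'}^{x} f > x - x' \text{ for some } x' \in [0,x)\Big\} \]
is open, and $|A(f) \cap [0,x]| \geq \min\{1,\alpha\}x$ for all $x \in [0,\rho]$. \end{lemma}

\begin{proof} Openness is clear. By Lebesgue's differentiation theorem, $f = 0$ almost everywhere outside $A := A(f)$. Let $x < \rho$, and let $x_{0}$ be the largest point of $[0,x] \setminus A$. Every component $(x_{1},x_{2})$ of $A \cap (0,x_{0})$ has $x_{2} \notin A$, so $\int_{x_{1}}^{x_{2}} f \leq x_{2} - x_{1}$. Summing gives $|A \cap [0,x_{0}]| \geq \alpha x_{0}$. Since $(x_{0},x] \subset A$, the claim follows. The case $x = \rho$ follows by continuity. \end{proof}

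\begin{proof}[Proof of Lemma \ref{mainLemma}] We may assume that $s < a$ and $s < 2$. Fix
\[ 0 < \beta < a - s \quad \text{and} \quad 0 < \kappa < 2 - s. \]
It suffices to prove that
\begin{equation}\label{goal} \beta + 2\kappa + 3/q \leq 1. \end{equation}
Indeed, letting $\beta \nearrow a - s$ and $\kappa \nearrow 2 - s$ then gives $3s \geq 3 + a + 3/q$.

\smallskip
\emph{Step 1: the scales at which dimension is lost.} Put $W(y) := h(1,1,y)$, so that $W(1) - W(0) \geq a - s > \beta$. Let $y_{0}$ minimise $W(y) - \beta y$ on $[0,1]$. Then $y_{0} < 1$, and $W(y) - W(y_{0}) \geq \beta(y - y_{0})$ for $y \in [y_{0},1]$. Let $\Sigma$ be the support of the measure $W'(y)\,dy$ on $[y_{0},1]$. Since $W$ is $1$-Lipschitz,
\begin{equation}\label{sigmaSize} y_{0} \in \Sigma, \qquad |\Sigma \cap [y_{0},y]| \geq \beta(y - y_{0}) \quad \text{for } y \in [y_{0},1]. \end{equation}
We claim that for all $y \in \Sigma$ and $c,x \in [0,1]$,
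\begin{equation}\label{flat} x - y \geq T((c - x)_{+}) \quad \Longrightarrow \quad D(c,x,y) = D(c,1,y). \end{equation}
The function $x \mapsto x - T((c - x)_{+})$ is strictly increasing. So the admissible $x$ form an interval ending at $1$, whose left endpoint depends continuously on $(c,y)$.

If $W'(y) > 0$, submodularity gives $\partial_{2}h(c,x,y) \geq W'(y) > 0$ wherever this derivative exists. At points of differentiability with admissible $x$, property (P4) then forces $d_{1} = 0$. By the theorems of Rademacher and Fubini, \eqref{flat} holds for almost every $(c,y)$ with $W'(y) > 0$. Such pairs are dense in $[0,1] \times \Sigma$, and the claim follows by continuity.

\smallskip
\emph{Step 2: the scales at which the projection is not full.} For $y \in \Sigma$, write $G_{y}(c) := D(c,1,y)$, and put $G := G_{y_{0}}$. By \eqref{flat}, $G(y_{0}) = D(y_{0},y_{0},y_{0})$. By submodularity and \eqref{boundary},
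\[ h(1,1,y_{0}) - h(y_{0},y_{0},y_{0}) \leq h(1,1,0) - h(y_{0},y_{0},0) \leq s(1 - y_{0}). \]
Therefore $G(1) - G(y_{0}) \geq (2 - s)(1 - y_{0}) > \kappa(1 - y_{0})$. Let $c_{0}$ maximise $G(c) - \kappa c$ on $[y_{0},1]$. Then $\rho := c_{0} - y_{0} > 0$, and
\[ G(c_{0}) - G(c_{0} - x) \geq \kappa x, \qquad x \in [0,\rho]. \]

Define $\omega_{1}(c) := 1 + G'(c)$ if $G'(c)$ exists and is positive, and $\omega_{1}(c) := 0$ otherwise. Define $\omega_{2}(\sigma) := 1 + (T \circ v)'(\sigma)$ for $\sigma \in V$, and $\omega_{2}(\sigma) := 0$ otherwise. Since $G' \leq 1$ and $(T \circ v)' = T'/(1 + T') \leq \tfrac{1}{2}$, we have $\omega_{1} \geq 2G'$ and $\omega_{2} \geq 3(T \circ v)'$ almost everywhere. Also, $T(v(x)) \geq x/q$ by (P2). Hence
\begin{equation}\label{weights} \int_{c_{0} - x}^{c_{0}} \omega_{1} \geq 2\kappa x \quad \text{and} \quad \int_{0}^{x} \omega_{2} \geq \frac{3x}{q}, \qquad x \in [0,\rho]. \end{equation}

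Call $c$ \emph{good} if $\omega_{1}(c) > 0$ and $h$ is differentiable at $u(c,\sigma)$ for almost every $\sigma \in V \cap (0,c)$. Call $\sigma$ \emph{good} if $\sigma \in V$ and $h$ is differentiable at $u(c,\sigma)$ for almost every $c > \sigma$. By Lemma \ref{wall}, almost every $c$ with $\omega_{1}(c) > 0$ is good, and so is almost every $\sigma$ with $\omega_{2}(\sigma) > 0$.

\smallskip
\emph{Step 3: an inequality along the surface.} Let $c_{1} < c_{2} \leq c_{0}$ and $\sigma_{1} < \sigma_{2}$, where $c_{1}$ and $\sigma_{1}$ are good. We claim that if $y \in \Sigma$ and $y \leq c_{1} - \sigma_{2}$, then
\begin{equation}\label{window} \int_{c_{1}}^{c_{2}} \omega_{1} + \int_{\sigma_{1}}^{\sigma_{2}} \omega_{2} \leq c_{2} - \sigma_{1} - y. \end{equation}

Write $R(c,\sigma) := D(u(c,\sigma))$. Let $c \in [c_{1},c_{2}]$ and $\sigma \in [\sigma_{1},\sigma_{2}]$, and put $x := c - v(\sigma)$. Since $c - \sigma \geq y$, we have $x - y \geq T(v(\sigma)) \geq T((c' - x)_{+})$ for all $c' \in [0,c]$. So \eqref{flat} gives $G_{y}(c') = D(c',x,y)$ for these $c'$. Taking $c' = c$ and varying the last coordinate, we get
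\begin{equation}\label{sandwich} G_{y}(c) \leq R(c,\sigma) \leq G_{y}(c) + (c - \sigma - y). \end{equation}
Moreover, supermodularity and $y_{0} \leq y \leq c - \sigma$ give
\begin{equation}\label{increments} G(c) - G(c') \leq G_{y}(c) - G_{y}(c') \leq D(c,x,c - \sigma) - D(c',x,c - \sigma). \end{equation}

We first vary $\sigma$, keeping $c = c_{1}$. For almost every $\sigma \in V \cap [\sigma_{1},\sigma_{2}]$, \eqref{increments} shows that $d_{0} \geq G'(c_{1}) > 0$ at $u(c_{1},\sigma)$. By \eqref{chain},
\[ -\partial_{\sigma}R(c_{1},\sigma) = d_{1}v'(\sigma) + d_{2} \geq T'(v(\sigma))v'(\sigma) + 1 = \omega_{2}(\sigma). \]
The function $R(c_{1},\cdot)$ is Lipschitz and non-increasing, and $\omega_{2} = 0$ outside $V$. Using \eqref{sandwich}, we obtain
\[ R(c_{1},\sigma_{1}) \geq R(c_{1},\sigma_{2}) + \int_{\sigma_{1}}^{\sigma_{2}} \omega_{2} \geq G_{y}(c_{1}) + \int_{\sigma_{1}}^{\sigma_{2}} \omega_{2}. \]

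We then vary $c$, keeping $\sigma = \sigma_{1}$. For almost every $c \in [c_{1},c_{2}]$, \eqref{increments} shows that $d_{0} \geq G_{y}'(c) \geq G'(c)$ at $u(c,\sigma_{1})$. If $G'(c) > 0$, then \eqref{chain} gives $d_{1} + d_{2} \geq G'(c) + 1$. In either case,
\[ \partial_{c}R(c,\sigma_{1}) = d_{0} + d_{1} + d_{2} \geq G_{y}'(c) + \omega_{1}(c). \]
Integrating and adding the previous estimate yields
\[ R(c_{2},\sigma_{1}) \geq G_{y}(c_{2}) + \int_{c_{1}}^{c_{2}} \omega_{1} + \int_{\sigma_{1}}^{\sigma_{2}} \omega_{2}. \]
Now \eqref{window} follows from the upper bound in \eqref{sandwich}.

\smallskip
\emph{Step 4: a sumset which avoids $\Sigma$.} In the notation of Lemma \ref{sun}, let
\[ A_{1} := A(\omega_{1}(c_{0} - \cdot)) \quad \text{and} \quad A_{2} := A(\omega_{2}), \]
with both functions restricted to $[0,\rho]$. We claim that $c_{0} - (A_{1} + A_{2})$ is disjoint from $\Sigma$.

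Suppose that $x_{1} \in A_{1}$, $x_{2} \in A_{2}$ and $y := c_{0} - x_{1} - x_{2} \in \Sigma$. There are $x_{i}' \in [0,x_{i})$ such that
\[ \int_{c_{0} - x_{1}}^{c_{0} - x_{1}'} \omega_{1} > x_{1} - x_{1}' \quad \text{and} \quad \int_{x_{2}'}^{x_{2}} \omega_{2} > x_{2} - x_{2}'. \]
Put $c_{2} := c_{0} - x_{1}'$ and $\sigma_{2} := x_{2}$. The weights vanish almost everywhere outside the good points. So we may raise the lower limits of integration to good points $c_{1} \geq c_{0} - x_{1}$ and $\sigma_{1} \geq x_{2}'$, keeping both strict inequalities. Then $y \leq c_{1} - \sigma_{2}$, and \eqref{window} gives
\[ (x_{1} - x_{1}') + (x_{2} - x_{2}') < c_{2} - \sigma_{1} - y \leq (x_{1} - x_{1}') + (x_{2} - x_{2}'). \]
This contradiction proves the claim.

By the claim and \eqref{sigmaSize}, $|(A_{1} + A_{2}) \cap [0,\rho]| \leq (1 - \beta)\rho$. By \eqref{weights}, Lemma \ref{sun} and Theorem \ref{mann}, the same measure is at least $\min\{1,2\kappa + 3/q\}\rho$. Since $\beta > 0$, this proves \eqref{goal}. \end{proof}

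\subsection{From profiles to Hausdorff dimension}

\begin{proof}[Proof of Theorem \ref{main}] By Lemmas \ref{limit} and \ref{mainLemma} and Fubini's theorem, almost every $\theta$ with $q(\theta) < \infty$ has the property that
\[ \liminf_{n \to \infty} \frac{I_{z,\theta}(n,n,0)}{n} \geq \min\left\{a,\ 1 + \frac{a}{3} + \frac{1}{q(\theta)},\ 2\right\} =: s_{0} \]
for $\mu$ almost every $z$. Fix such a $\theta$, and write $F := (X_{0}^{\theta},X_{1}^{\theta})$. Since $K \subset [0,1)^{3}$, the number $2^{-I_{z,\theta}(n,n,0)}$ is the measure, under the push-forward of $\mu$ by $F$, of the dyadic square of side $2^{-n}$ containing $F(z)$. The mass distribution principle gives $\Hd F(K) \geq s_{0}$.

For $e = \gamma(\theta)/|\gamma(\theta)|$, the maps $F$ and $\pi_{e}$ have the same kernel, so $\Hd \pi_{e}(K) \geq s_{0}$. Let $a \nearrow \Hd K$ along a sequence. The last assertion of the theorem holds because $1 + \tfrac{a}{3} + \tfrac{1}{3} \geq \min\{a,2\}$ for all $a$. \end{proof}

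\section{Sharpness}\label{sharpSection}

\subsection{A common construction} Given $q > 2$, put $M_{k} := 2^{k!}$, $c_{1} := 1$ and $c_{k + 1} := 2^{-\lceil (q - 2)k! \rceil}$. Thus $c_{k + 1} \leq M_{k}^{2 - q} \leq 2c_{k + 1}$, and $1/c_{k}$ is an integer of size $M_{k}^{o(1)}$. We will choose uniformly Lipschitz functions $g_{k}$ on $[0,1]$, with $g_{k}$ affine between consecutive points of $M_{k}^{-1}\Z$, and set
\[ \varphi := \sum_{i \geq 1} (c_{i} - c_{i + 1})g_{i}, \qquad \varphi_{k} := \sum_{i < k} (c_{i} - c_{i + 1})g_{i} + c_{k}g_{k}. \]
Then
\begin{equation}\label{tail} |\varphi - \varphi_{k}| \leq c_{k + 1}\sup_{i > k} \|g_{i} - g_{k}\|_{\infty}. \end{equation}
The curve is given by \eqref{graph}, with $\Lambda$ the identity.

To bound its order of contact, note that the determinant of $\gamma(\theta' - r')$, $\gamma(\theta')$, $\gamma(\theta' + r')$ has absolute value $r'|\Delta|$, where $\Delta$ is the second difference $\varphi(\theta' + r') - 2\varphi(\theta') + \varphi(\theta' - r')$. If the three vectors lie within $w$ of a $2$-dimensional subspace, the determinant is $O(wr')$. So, for $e = \gamma(\theta)/|\gamma(\theta)|$, every second difference taken inside $[\theta - r,\theta + r]$ is $O(w(e,Cr))$.

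The sets $K$ will be products $K_{0} \times K_{1} \times K_{2}$, where
\[ K_{i} := \{x \in [0,1] : \dist(x,N_{k,i}^{-1}\Z) \leq \delta_{k} \text{ for all } k \geq k_{0}\}. \]
Here $\delta_{k}$ is a fixed negative power of $M_{k}$, the $N_{k,i}$ are integers of size $\delta_{k}^{-a_{i} + o(1)}$ with $0 < a_{i} < 1$, and $k_{0}$ is large. It is standard that $\Hd K_{i} = a_{i}$, see \cite[Examples 4.6 and 4.7]{Fa2}. The product inequality and the obvious coverings at the scales $\delta_{k}$ give $\Hd K = a_{0} + a_{1} + a_{2}$.

Suppose that $|\varphi - \varphi_{k}| \lesssim \delta_{k}$, and that every affine piece $b\theta + b'$ of $\varphi_{k}$ satisfies
\begin{equation}\label{arith} b/N_{k,1},\ b'/N_{k,2} \in (c_{k}/N_{k,0})\Z. \end{equation}
Then $z_{0} - bz_{1} - b'z_{2}$ is within $O(\delta_{k})$ of $(c_{k}/N_{k,0})\Z$ for all $z \in K$. So $K$ lies within $O(\delta_{k})$ of $O(N_{k,0}/c_{k})$ planes with normal $(1,-b,-b')$. For $\theta$ in the corresponding interval, the inner product of this normal with $\gamma(\theta)$ is $\varphi(\theta) - \varphi_{k}(\theta) = O(\delta_{k})$. Hence $\pi_{e}(K)$ is covered by $O(N_{k,0}/(c_{k}\delta_{k}))$ discs of radius $\delta_{k}$, and
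\begin{equation}\label{upper} \Hd \pi_{e}(K) \leq 1 + a_{0}, \qquad e \in \Gamma. \end{equation}

\subsection{The two examples}

\begin{proof}[Proof of Theorem \ref{sharp}(a)] Let $g_{k}$ interpolate $\theta^{2}$ at the points of $M_{k}^{-1}\Z$, so that $0 \leq g_{k} - \theta^{2} \leq M_{k}^{-2}/4$. Then $\varphi$ is convex. Its derivative is a sum of monotone step functions, so $\varphi'' = 0$ almost everywhere.

Let $\theta \in (0,1)$, let $k$ be large, and let $M_{k}^{-1} \leq r < M_{k - 1}^{-1}$. The second difference of $g_{k}$ at $\theta$ with step $r$ is at least $r^{2}$, and those of the other $g_{i}$ are non-negative. So the second difference of $\varphi$ is $\gtrsim c_{k}r^{2} \gtrsim r^{q}$. Thus $q(\theta) \leq q$.

If $1 + \tfrac{a}{3} + \tfrac{1}{q} \geq \min\{a,2\}$, any compact set of dimension $a$ will do. Otherwise $0 < \tfrac{a}{3} - \tfrac{1}{q}$ and $\tfrac{a}{3} + \tfrac{1}{q} < 1$. Take
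\[ \delta_{k} := M_{k}^{-q}, \quad N_{k,2} := \lfloor \delta_{k}^{-a/3 + 1/q} \rfloor, \quad N_{k,1} := M_{k}N_{k,2}, \quad N_{k,0} := M_{k}^{2}N_{k,2}. \]
Then $(a_{0},a_{1},a_{2}) = (\tfrac{a}{3} + \tfrac{1}{q},\tfrac{a}{3},\tfrac{a}{3} - \tfrac{1}{q})$, and $|\varphi - \varphi_{k}| \leq \delta_{k}$ by \eqref{tail}. The pieces of $\varphi_{k}$ have $b \in (c_{k}/M_{k})\Z$ and $b' \in (c_{k}/M_{k}^{2})\Z$. So \eqref{arith} holds, and \eqref{upper} finishes the proof. \end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(b)] Take $q = 3$, so that $c_{k + 1} = 1/M_{k}$. Let $g_{k}$ take the value $\lfloor j^{2}/M_{k} \rfloor/M_{k}$ at $j/M_{k}$. Its slopes lie in $\{0,1,2\}$, and $|g_{k} - \theta^{2}| \leq 1/M_{k}$. Put
\[ \delta_{k} := M_{k}^{-2}, \qquad N_{k,2} := \lfloor \delta_{k}^{-1/3} \rfloor, \qquad N_{k,0} = N_{k,1} := M_{k}N_{k,2}. \]
Then $(a_{0},a_{1},a_{2}) = (\tfrac{5}{6},\tfrac{5}{6},\tfrac{1}{3})$, and $|\varphi - \varphi_{k}| \leq 2\delta_{k}$ by \eqref{tail}. The pieces of $\varphi_{k}$ have $b \in c_{k}\Z$ and $b' \in (c_{k}/M_{k})\Z$, so \eqref{arith} holds. Thus $\Hd K = 2$, and $\Hd \pi_{e}(K) \leq \tfrac{11}{6}$ for all $e \in \Gamma$.

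It remains to check the order of contact. Almost every $\theta$ satisfies $2\theta \notin \Z$ and $\dist(\theta,M_{k}^{-1}\Z) \geq 1/(k^{2}M_{k})$ for all large $k$. Fix such a $\theta$ and a large constant $C = C(\theta)$, and let
\[ C/M_{k} \leq r \leq 1/(k^{2}M_{k - 1}). \]
On $[\theta - r,\theta + r]$, the function $\varphi$ equals $c_{k}g_{k} + O(M_{k}^{-2})$ plus an affine function.

If $r^{2} \geq 9/M_{k}$, the second difference of $g_{k}$ at $\theta$ with step $r$ is at least $r^{2}$. If $r^{2} < 9/M_{k}$, note that the mean slope of $g_{k}$ on $[\theta - \tfrac{r}{2},\theta + \tfrac{r}{2}]$ is $2\theta + O(1/C)$, which is not an integer. So $g_{k}$ has a corner in this interval. There, its second difference with step $1/M_{k}$ has size at least $1/M_{k} > r^{2}/9$.

In both cases the error $O(M_{k}^{-2})$ is negligible, and $\varphi$ has a second difference of size $\gtrsim c_{k}r^{2} \geq r^{3}$ inside $[\theta - r,\theta + r]$. Every small radius is within a factor $O(k^{2}) = r^{-o(1)}$ of one treated above, and $w(e,r)$ is monotone in $r$. Hence $q(\theta) \leq 3$. By Theorem \ref{main}, the curve cannot be convex. \end{proof}

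\appendix

\section{The planar estimate}\label{appendixA}

\begin{proof}[Proof of Lemma \ref{planar}] We treat the two terms of $\psi$ separately.

\emph{The exponent $\alpha/2$.} Put $N := (LM)^{4/\tau}$, and let $B_{\lambda}$ be the set of $x \in S$ with $\mu_{0}(\calT_{\lambda}(x)) \geq N\delta^{\alpha/2}$. This set is covered by at most $\delta^{-\alpha/2}/N$ strips, so we may assume that $N \leq 1/\delta$. If $|\lambda - \lambda'| \geq 1/N$, the intersection of a strip of $\calT_{\lambda}$ with a strip of $\calT_{\lambda'}$ is covered by $O(N)$ discs of radius $\delta$. Hence
\[ \mu_{0}(B_{\lambda} \cap B_{\lambda'}) \lesssim \delta^{-\alpha}N^{-2} \cdot N \cdot L\delta^{\alpha} = L/N. \]
The remaining pairs $(\lambda,\lambda')$ have $\nu_{0} \times \nu_{0}$ measure at most $LN^{-\tau}$. By the Cauchy--Schwarz inequality,
\[ \Big(\int \mu_{0}(B_{\lambda}) \, d\nu_{0}\Big)^{2} \leq \iint \mu_{0}(B_{\lambda} \cap B_{\lambda'}) \, d\nu_{0} \, d\nu_{0} \lesssim LN^{-\tau} \leq M^{-4}. \]

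\emph{The exponent $\psi_{0} := \min\{1,\alpha + \tau - 1\}$.} Let $\mu_{1} := \mu_{0}|_{S}$. Majorising the indicator of $[-\delta,\delta]$ by a function with Fourier support in $[-1/\delta,1/\delta]$ gives
\[ \int \mu_{1}(\calT_{\lambda}(x)) \, d\mu_{1}(x) \lesssim \delta \int_{|\omega| \leq 1/\delta} |\widehat{\mu_{1}}(\omega,-\lambda\omega)|^{2} \, d\omega. \]
Since $\mu_{1}$ is supported in the unit square, $|\widehat{\mu_{1}}|^{2} \lesssim |\widehat{\mu_{1}}|^{2} * \chi$, where $\chi(\eta) := (1 + |\eta|)^{-10}$. Consider the kernel
\[ \mathcal{K}(\eta) := \iint_{|\omega| \leq 1/\delta} \chi(\eta - (\omega,-\lambda\omega)) \, d\omega \, d\nu_{0}(\lambda). \]
For $|\eta| > 4/\delta$ we have $\mathcal{K}(\eta) \lesssim |\eta|^{-9}$. For $|\eta| \leq 4/\delta$, the hypothesis on $\nu_{0}$ gives
\[ \mathcal{K}(\eta) \lesssim \int (1 + |\eta_{2} + \lambda\eta_{1}|)^{-9} \, d\nu_{0}(\lambda) \lesssim L(1 + |\eta|)^{-\tau}. \]
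The hypothesis on $\mu_{1}$ gives $\int_{|\eta| \leq R} |\widehat{\mu_{1}}|^{2} \lesssim LR^{2 - \alpha}$ for $1 \leq R \leq 4/\delta$. Summing over dyadic $R$, we obtain
\[ \iint \mu_{1}(\calT_{\lambda}(x)) \, d\mu_{1} \, d\nu_{0} \lesssim \delta \int |\widehat{\mu_{1}}|^{2}\mathcal{K} \lesssim (m + 1)L^{2}\delta^{\psi_{0}}. \]
So $\mu_{1}(\calT_{\lambda}(x)) < L^{2}M\delta^{\psi_{0}}$ outside a set of $\mu_{1} \times \nu_{0}$ measure $\lesssim (m + 1)/M$. For each $\lambda$, the strips with $\mu_{1}(\calT) \leq \mu_{0}(\calT)/M$ have total $\mu_{1}$ measure at most $1/M$. All remaining pairs $(x,\lambda)$ with $x \in S$ satisfy $\mu_{0}(\calT_{\lambda}(x)) < (LM)^{2}\delta^{\psi_{0}}$, which completes the proof. \end{proof}

\end{document}
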